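\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}

\newcommand{\E}{\mathbf{E}}
\newcommand{\alg}{\mathcal{A}}
\newcommand{\mech}{\mathcal{M}}
\newcommand{\calt}{\mathcal{T}}
\newcommand{\Feas}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\apx}{\mathrm{approx}}
\newcommand{\Fq}{\mathbb{F}_q}

\title{On the Computational Cost of Truthfulness in\\ Single-Parameter Mechanism Design}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how much welfare is lost when an efficient algorithm for single-parameter agents is required to be truthful. Chawla, Immorlica and Lucier proved that black-box transformations into truthful-in-expectation mechanisms can lose a factor $\Omega(n^{1/20})$ with $n$ agents. They left open whether there is a gap when the mechanism is not confined to black-box access. We show that there is. For every $\eta>0$ we give an explicit single-parameter welfare problem that has a polynomial-time $(1-o(1))$-approximation, while no polynomial-time truthful-in-expectation mechanism achieves ratio $n^{-1/4+\eta}$ unless $\mathrm{NP}=\mathrm{RP}$. We also show that the optimal loss of a black-box transformation with polynomially many queries is $\Theta(\sqrt n)$, both for binary and for arbitrary nonnegative values. Finally, for makespan and Bayesian truthfulness, we raise the black-box lower bound from $n^{1/2-\delta}$ to $\Omega(n/\log n)$.
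\end{abstract}

\section{Introduction}

An algorithm that allocates resources among self-interested agents has to run quickly, and it has to give the agents a reason to report their preferences honestly. For social welfare, the Vickrey--Clarke--Groves mechanism meets both demands whenever the optimum can be computed efficiently. When only an approximation can be computed, the two demands may conflict. A basic task of algorithmic mechanism design is to measure this conflict.

The conflict has been hard to exhibit for single-parameter agents, whose private information is one number. Truthfulness then asks only that an agent's allocation not decrease when her bid increases, and many approximation algorithms have been adapted to satisfy this condition. Chawla, Immorlica and Lucier~\cite{CIL} showed that the adaptation cannot be automated. Suppose a polynomial-time transformation sees an algorithm only through its inputs and outputs, and always produces a rule that is truthful in expectation (TIE). Then it sometimes worsens the approximation ratio by a factor $n^c$. Their proof gives a loss of $\Omega(n^{1/20})$.

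That theorem rests on hiding the feasibility constraint from the transformation, and it comes with no matching upper bound. It leaves two questions.
\begin{itemize}
\item Is there a single-parameter welfare problem for which \emph{every} efficient truthful mechanism, with full knowledge of the problem, is much worse than some efficient algorithm?
\item How much does the \emph{best} black-box transformation lose?
\end{itemize}
The first is singled out as an open problem in~\cite{CIL}. We answer it affirmatively, assuming $\mathrm{NP}\ne\mathrm{RP}$, and we answer the second up to constant factors.

\paragraph{Our results and techniques.}
Our main result, Theorem~\ref{thm.main}, gives an explicit problem with values in $[n^{-1/2},1]$ for which a polynomial-time algorithm achieves ratio $1-o(1)$, and polynomial-time TIE mechanisms cannot achieve $n^{-1/4+\eta}$. Some complexity assumption is needed, since if $\mathrm{P}=\mathrm{NP}$ then the exact optimum is computable. Polynomial gaps persist when agents may have any nonnegative value (Theorem~\ref{thm.unrestricted}).

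Our black-box bounds are unconditional. With $(n/s)^s$ queries and binary values, the optimal loss is $\Theta(\sqrt{n/s})$ (Theorem~\ref{thm.tight}). Almost the same lower bound holds when the algorithm is nearly optimal, there are just two feasible allocations, and the transformation can test feasibility (Theorem~\ref{thm.nearopt}). We also strengthen the makespan theorem of~\cite{CIL}, which concerns Bayesian incentive compatible (BIC) transformations. Table~\ref{tab.results} compares the bounds.

\begin{table}[h]
\centering\small
\begin{tabular}{|l|c|c|}
\hline
 & Chawla et al.~\cite{CIL} & This paper\\
\hline\hline
Welfare, arbitrary polytime TIE mechanisms & open & $n^{1/4-\eta}$ (Section~\ref{sec.separation})\\
\hline
Welfare, TIE transformations & $\Omega(n^{1/20})$ & $\Theta(\sqrt n)$ (Section~\ref{sec.blackbox})\\
\hline
\quad for algorithms with constant ratio & $\Omega(n^{1/20})$ & $\Omega(\sqrt{n/\log n})$ (Section~\ref{sec.blackbox})\\
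\hline
Expected makespan, BIC transformations & $\Omega(n^{1/2-\delta})$ & $\Omega(n/\log n)$ (Section~\ref{sec.makespan})\\
\hline
\end{tabular}
\caption{The factor lost to truthfulness. The first row assumes $\mathrm{NP}\neq\mathrm{RP}$. In the other rows the transformation makes polynomially many queries.}
\label{tab.results}
\end{table}

The main construction has a default allocation and a secret allocation. The secret allocation gives much more than the default to a small set $S$ of agents, and \emph{slightly more to everyone else}. It is substantially better than the default only when the bids are concentrated on $S$. In that case the bids reveal $S$, so an approximation algorithm has little difficulty. A truthful mechanism must also use the secret allocation on such bids. But every agent prefers that allocation, so its probability cannot drop when any bid rises. The mechanism must therefore still produce it when all bids are at their maximum and reveal nothing. We let $S$ encode a satisfying assignment of a circuit under a list-decodable code. The algorithm then only has to decode, while the mechanism has to solve satisfiability.

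\paragraph{Related Work.}
The closest work is~\cite{CIL}. From it we take the idea of following monotonicity along a chain of bid increases, the use of hidden random sets, and the placement of a few long jobs on fast machines in the makespan construction. Pass and Seth~\cite{PS} extended the welfare impossibility, assuming one-way functions, to transformations that know the feasibility constraint. Their theorem is still about black-box use of an algorithm. Suksompong~\cite{Suk} gave positive and negative black-box results for downward-closed constraints. Gergatsouli, Lucier and Tzamos~\cite{GLT} proved query lower bounds for preserving expected welfare, for maximal-in-distributional-range transformations and for one multi-parameter agent.

Separations that do not involve a black box are known for multi-parameter welfare problems, including public projects and combinatorial auctions~\cite{PSS,Dob,DuV,DVa}. Babaioff, Dobzinski and Ron~\cite{BDR} obtained a separation in single-crossing domains for a specially constructed objective. Ours is for social welfare with linear utilities, and we know of no earlier separation in this setting. The use of list decoding and unique satisfiability to make an oracle lower bound explicit is due to Dobzinski and Vondr\'ak~\cite{DVb}, who applied it to submodular optimization.

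On the positive side, BIC transformations can preserve expected welfare almost exactly~\cite{HL,HKM,BH,DHKN}. Prior-free reductions are known for single-valued combinatorial auctions~\cite{BLP}, symmetric problems~\cite{HWZ}, and packing problems with an FPTAS~\cite{DR}. Our transformations need no structure in the feasibility constraint. Their analysis balances a few large contributions against many small ones, as in the square-root approximations of~\cite{DNS,GHIM}.

\section{Preliminaries}

\paragraph{Optimization Problems.}
There are $n$ agents. Agent $i$ has a private value $v_i$ in a known set $V_i\subseteq[0,\infty)$, and $V=\prod_iV_i$. An instance specifies a finite set $\Feas\subseteq[0,\infty)^n$ of feasible allocations. The welfare of $x\in\Feas$ is $v\cdot x$, and $\OPT(v)$ is its maximum over $\Feas$. An algorithm $\alg$ is a possibly randomized map from $V$ to $\Feas$. Its approximation ratio is
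\[
\apx_\Feas(\alg)=\inf_{v\in V:\ \OPT(v)>0}\frac{\E[v\cdot\alg(v)]}{\OPT(v)}.
\]
We write $\one_S$ for the indicator vector of $S$, $\one$ for the all-ones vector, $e_i$ for $\one_{\{i\}}$, and $v(S)$ for $\sum_{i\in S}v_i$.

\paragraph{Mechanisms.}
An agent's utility is $v_ix_i$ minus her payment. An algorithm $\mech$ is TIE if, with suitable payments, honest bidding maximizes each agent's expected utility for all bids of the others. This holds exactly when $\mech$ is \emph{monotone}, meaning that $\E[\mech_i(v_i,v_{-i})]$ is non-decreasing in $v_i$ for all $i$ and $v_{-i}$~\cite{Mye,AT}. Deterministic and universally truthful mechanisms are special cases. Given a product prior, $\mech$ is BIC exactly when this monotonicity holds after averaging over $v_{-i}$.

\paragraph{Transformations.}
A \emph{$Q$-query transformation} $\calt$ is a randomized procedure that knows $V$ and the prior, if there is one. On each input it makes at most $Q$ adaptive queries to an algorithm $\alg$, and it returns one of the allocations it has received. This is the only way to guarantee feasibility when $\Feas$ is unknown~\cite{CIL,GLT}. We write $\calt(\alg)$ for the resulting algorithm. We call $\calt$ TIE, or BIC, if $\calt(\alg)$ always is. Its \emph{loss} on $(\Feas,\alg)$ is $\apx_\Feas(\alg)/\apx_\Feas(\calt(\alg))$.

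A transformation \emph{with a feasibility oracle} may also use its queries to ask whether a vector lies in $\Feas$, and it may return any feasible allocation. Our query lower bounds place no limit on other computation.

\section{A Computational Separation for Social Welfare}
\label{sec.separation}

In this section the mechanism sees the whole instance, and is restricted only by its running time.

\subsection{Problem definition and main theorem}

A welfare problem is \emph{explicit} if instances and feasible allocations are described by $\mathrm{poly}(n)$ bits, and feasibility can be decided in polynomial time from these descriptions. Algorithms and mechanisms receive an instance and a rational bid vector. Their guarantees must hold on every instance.

\begin{thm}
\label{thm.main}
For every $\eta\in(0,1/4)$ there is an explicit single-parameter welfare problem with $V_i=[n^{-1/2},1]$ such that:
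\begin{enumerate}
\item[(a)] a deterministic polynomial-time algorithm has approximation ratio $1-O(n^{-c})$, for some $c=c(\eta)>0$;
\item[(b)] unless $\mathrm{NP}=\mathrm{RP}$, no randomized polynomial-time TIE algorithm has approximation ratio at least $n^{-1/4+\eta}$.
\end{enumerate}
Part (b) holds even if values are restricted to $\{n^{-1/2},1\}$.
\end{thm}

The proof uses two classical results.

\begin{fact}[Guruswami and Sudan~\cite{GS}]
\label{fact.gs}
Let $k\ge1$, and let $R$ be a set of $j$ points of $\Fq^2$, whose first coordinates need not be distinct. The polynomials of degree at most $k$ whose graphs contain more than $\sqrt{kj}$ points of $R$ can be listed deterministically in time $\mathrm{poly}(j,k,q)$.
\end{fact}

\begin{fact}[Valiant and Vazirani~\cite{VV}]
\label{fact.vv}
There is a randomized polynomial-time map on Boolean circuits that sends unsatisfiable circuits to unsatisfiable circuits, and sends each satisfiable circuit, with inverse-polynomial probability, to a circuit with exactly one satisfying assignment.
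\end{fact}

Suppose a polynomial-time procedure finds the satisfying assignment of every uniquely satisfiable circuit with inverse-polynomial probability. Applying Fact~\ref{fact.vv}, checking the assignment and repeating then shows that $\mathrm{NP}=\mathrm{RP}$.

\subsection{Construction}

Let $d=\lceil1/\eta\rceil$. For an integer $k$, let $q$ be the least prime with $q\ge k^{2d}$, so that $q\le2k^{2d}$. Set
\[
n=q^2,\qquad \gamma=k^{1-d}.
\]
We consider only $k$ large enough that $k\ge\max\{10,\,1+\ln n\}$. Since $n^{-1/4}\ge k^{-d}/\sqrt2$ and $n^\eta\ge k^4$,
\begin{equation}
\label{eq.params}
n^{-1/4+\eta}\ge k^3\gamma/\sqrt2\ge10k\gamma .
\end{equation}

The agents are the points of $\Fq^2$. For $w\in\{0,1\}^k$ define
\[
S_w=\Big\{\Big(a,\ \sum_{j=1}^k w_ja^{j-1}\Big): a\in\Fq\Big\}.
\]
This is a set of $q$ agents, from which $w$ can be recovered by interpolation.

From now on a \emph{circuit} has $k$ inputs and at most $k^2$ gates. Any Boolean circuit can be brought into this form by adding inputs that are required to be zero. This takes polynomial time and preserves the number of satisfying assignments.

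\paragraph{Feasible Allocations.}
An instance is a circuit $C$. Its feasible set is
\[
\Feas_C=\{\one\}\cup\{X_w: C(w)=1\},\qquad\text{where}\quad
X_w=\Big(1+\frac1k\Big)\one+\frac1{k\gamma}\one_{S_w}.
\]
The vector $X_w$ determines $S_w$ and hence $w$, so the problem is explicit.

\paragraph{The Algorithm.}
On input $v$, algorithm $\alg_C$ computes the list $L(v)$ of Lemma~\ref{lem.decode} below. It returns the allocation of largest welfare among $\one$ and those $X_w$ with $w\in L(v)$ and $C(w)=1$.

\subsection{Analysis}

We first show that $w$ can be recovered from any bid vector that puts enough weight on $S_w$. This is a simple form of soft-decision decoding; see~\cite{GS,KV} for sharper versions.

\begin{lem}
\label{lem.decode}
Given a rational vector $v\ge0$, one can compute in polynomial time a list $L(v)\subseteq\{0,1\}^k$ such that $v(S_w)\le k\|v\|_2$ for every $w\notin L(v)$.
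\end{lem}
\begin{proof}
Sort the values as $v_{(1)}\ge\dots\ge v_{(n)}$, put $v_{(n+1)}=0$, and let $R_j$ consist of the first $j$ agents in this order. By Fact~\ref{fact.gs} we can list all $w$ such that $|S_w\cap R_j|>\sqrt{kj}$ for some $j$. For any other $w$, summation by parts gives
\[
v(S_w)=\sum_{j=1}^n\big(v_{(j)}-v_{(j+1)}\big)|S_w\cap R_j|
\le\sqrt k\sum_{j=1}^n v_{(j)}\big(\sqrt j-\sqrt{j-1}\big)
\le\sqrt k\sum_{j=1}^n\frac{v_{(j)}}{\sqrt j}.
\]
By Cauchy--Schwarz this is at most $\sqrt{k(1+\ln n)}\,\|v\|_2\le k\|v\|_2$.
\end{proof}

\begin{lem}
\label{lem.approx}
For every circuit $C$, $\apx_{\Feas_C}(\alg_C)\ge1-2/k$.
\end{lem}
\begin{proof}
Let $v\in[1/q,1]^n$. Then $\|v\|_1\ge q$, so $\|v\|_2^2\le\|v\|_1\le\|v\|_1^2/q$. Every $w\notin L(v)$ therefore has $v(S_w)\le k\|v\|_1/\sqrt q\le\gamma\|v\|_1$, and hence $v\cdot X_w\le(1+2/k)\|v\|_1$. The algorithm considers all the other feasible allocations, including $\one$, whose welfare is $\|v\|_1$.
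\end{proof}

The next lemma describes what monotonicity forces. It applies to any instance. The main theorem needs only the case $\rho=0$.

\begin{lem}
\label{lem.chain}
Let $\mech$ be a monotone algorithm for $\Feas$, let $X\in\Feas$, and let $v,v'\in V$ satisfy $v\le v'$. Suppose there are numbers $H>b$ and $\rho\ge0$ such that, for every agent $i$ with $v_i<v_i'$,
\[
X_i=H\qquad\text{and}\qquad b\le x_i\le b+\rho\ \text{ for all }x\in\Feas\setminus\{X\}.
\]
Then $\Pr[\mech(v')=X]\ge\Pr[\mech(v)=X]-n\rho/(H-b)$.
\end{lem}
\begin{proof}
Move from $v$ to $v'$ by raising one bid at a time. Consider the step that raises the bid of agent $i$, and let $f$ and $f'$ be the probabilities of $X$ before and after it. The expected allocation of $i$ is at least $b+f(H-b)$ before the step, and at most $b+f'(H-b)+\rho$ after it. Monotonicity gives $f'\ge f-\rho/(H-b)$. There are at most $n$ steps.
\end{proof}

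\subsection{Proof of Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Part (a) is Lemma~\ref{lem.approx}, since $k=\Theta(n^{1/(4d)})$.

For part (b), let $\mech$ be a polynomial-time TIE algorithm with ratio at least $n^{-1/4+\eta}$. Let $C$ have a unique satisfying assignment $w$, so that $\Feas_C=\{\one,X_w\}$. Let $v$ equal $1$ on $S_w$ and $1/q$ elsewhere. Then $v\cdot\one\le2q$, while $\OPT(v)=v\cdot X_w\ge q/(k\gamma)$. By~\eqref{eq.params},
\[
10k\gamma\le\frac{\E[v\cdot\mech(v)]}{\OPT(v)}\le\Pr[\mech(v)=X_w]+2k\gamma .
\]
Now apply Lemma~\ref{lem.chain} with $v'=\one$, $H=1+1/k$, $b=1$ and $\rho=0$. It gives
\[
\Pr[\mech(\one)=X_w]\ge8k\gamma=8k^{2-d}.
\]
The bid vector $\one$ does not depend on $w$. Running $\mech$ on $C$ with these bids therefore finds $w$ in polynomial time with inverse-polynomial probability, and so $\mathrm{NP}=\mathrm{RP}$. The argument used only the values $1/q$ and $1$.
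\end{proof}

\subsection{Unrestricted values}

Lemma~\ref{lem.approx} uses the positive lower bound on values, a feature that the instances of~\cite{CIL} also have. We now show that a polynomial gap does not depend on it.

\begin{thm}
\label{thm.unrestricted}
Let $\eta\in(0,1/4)$ and $V_i=[0,\infty)$.
\begin{enumerate}
\item[(a)] Some explicit problem has a deterministic polynomial-time algorithm of ratio $1/3$, but no deterministic polynomial-time truthful algorithm of ratio $n^{-1/4+\eta}$ unless $\mathrm{P}=\mathrm{NP}$.
\item[(b)] For some $\beta=n^{-O(1)}$, some explicit problem has a deterministic polynomial-time algorithm of ratio $\beta$, but no polynomial-time TIE algorithm of ratio $\beta n^{-1/4+\eta}$ unless $\mathrm{NP}\subseteq\mathrm{P/poly}$.
\end{enumerate}
\end{thm}

We keep the notation above and put $K=k^{d+1}$. Then $K\gamma=k^2$ and $K\le\gamma q$. Since $\|v\|_2^2\le\|v\|_\infty\|v\|_1$, Lemma~\ref{lem.decode} gives
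\begin{equation}
\label{eq.unlisted}
v(S_w)\le\max\{K\|v\|_\infty,\ \gamma\|v\|_1\}\qquad\text{for all } w\notin L(v).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm.unrestricted}(a)]
For a circuit $C$, the feasible allocations are $\gamma\one$, the vectors $Ke_i$, and the vectors $X_w=2\gamma\one+\one_{S_w}$ with $C(w)=1$. The algorithm returns the best of these, ignoring $X_w$ for $w\notin L(v)$. By~\eqref{eq.unlisted} its ratio is at least $1/3$.

Let $\mech$ be deterministic and monotone, with ratio at least $n^{-1/4+\eta}>\gamma$, and suppose $C(w)=1$. Consider the inputs $\one_T$ with $T\supseteq S_w$. On each of them $\OPT\ge q$, so $\mech$ cannot return any $Ke_i$, whose welfare is at most $\gamma q$. For the same reason it cannot return $\gamma\one$ when $T=S_w$. Thus it returns some $X_{w'}$ there.

Add agents to $T$ one at a time. If the current output is some $X_{w'}$, then the agent about to be added receives at least $2\gamma$. By monotonicity the next output is not $\gamma\one$, so it is again some $X_{w''}$. Hence $\mech(\one)$ reveals a satisfying assignment of $C$.
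\end{proof}

A randomized mechanism could mix in allocations like $Ke_i$ to restore monotonicity. To prevent this, we make $X_w$ very large outside $S_w$. We then add a much better allocation, protected by a second circuit, so that the bids $\one_{S_w}$ are a worst case for the approximation ratio.

\begin{proof}[Proof of Theorem~\ref{thm.unrestricted}(b)]
Put $H=2nK/\gamma$ and $\beta=\gamma/H$. An instance is an ordered pair $(C,C')$ of circuits with $k$ inputs. Its feasible allocations are
\begin{align*}
P_i&=\gamma\one+Ke_i &&\text{for every agent } i,\\
X_w&=\one_{S_w}+H(\one-\one_{S_w}) &&\text{if } C(w)=1,\\
Z_{w,w'}&=\frac{1+\sum_j2^{-j}w'_j}{2\beta}\,\one_{S_w} &&\text{if } C(w)=C'(w')=1.
\end{align*}
We can read $w$ from $X_w$, and both $w$ and $w'$ from $Z_{w,w'}$, so the problem is explicit.

The algorithm returns the best among the $P_i$ and the feasible $X_w$ with $w\in L(v)$. Its welfare is at least $\gamma\|v\|_1=\beta H\|v\|_1$, which is at least $\beta$ times the welfare of any $P_i$ or $X_w$. Its welfare is also at least $v(S_w)$ whenever $C(w)=1$: use $X_w$ if $w\in L(v)$, and~\eqref{eq.unlisted} otherwise. Since $v(S_w)\ge\beta\,v\cdot Z_{w,w'}$, the ratio is at least $\beta$.

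Let $\mech$ be a polynomial-time TIE algorithm with ratio at least $\beta n^{-1/4+\eta}\ge10\gamma\beta$. Suppose $C$ and $C'$ have unique satisfying assignments $w$ and $w'$. On bids $\one_{S_w}$, let $f$ and $z$ be the probabilities that $\mech$ returns $X_w$ and $Z_{w,w'}$. At these bids each $P_i$ has welfare at most $2\gamma q$, $X_w$ has welfare $q$, and $Z_{w,w'}$ has welfare between $q/(2\beta)$ and $q/\beta$. Therefore
\[
5\gamma q\le2\gamma q+fq+zq/\beta,
\]
so $f\ge2\gamma$ or $z\ge\gamma\beta$. If $f\ge2\gamma$, then Lemma~\ref{lem.chain} with $b=0$ and $\rho=2K$ gives $\Pr[\mech(\one)=X_w]\ge\gamma$. So on the instance $(C,C')$ at least one of the following holds:
\begin{enumerate}
\item[(i)] $\mech(\one)$ reveals $w$ with probability at least $\gamma$;
\item[(ii)] $\mech(\one_{S_w})$ reveals $w'$ with probability at least $\gamma\beta$.
\end{enumerate}
Say that $C'$ \emph{helps} $C$ in case (i), and that $C$ helps $C'$ in case (ii). In either case, knowing the helper and its satisfying assignment lets us solve the other circuit with inverse-polynomial probability.

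We finish with the tournament argument that Ko~\cite{Ko} used for P-selective sets. Of any two uniquely satisfiable circuits with $k$ inputs, one helps the other, and each helps itself. By averaging, every nonempty collection of such circuits has a member that helps at least half of the collection. Select this member, delete the circuits it helps, and repeat. There are $2^{\mathrm{poly}(k)}$ circuits, so after $\mathrm{poly}(k)$ selections every uniquely satisfiable circuit has a selected helper.

Take the selected circuits and their assignments as advice. Given a circuit, try both (i) and (ii) with each selected circuit as the helper. By Fact~\ref{fact.vv}, this yields a randomized polynomial-time algorithm for satisfiability with polynomial advice. Amplifying its success probability and fixing its coins gives $\mathrm{NP}\subseteq\mathrm{P/poly}$.
\end{proof}

We close this section with the limits of these results. Like the instances of~\cite{CIL}, ours have non-binary allocations and are not downward closed, and we do not obtain a separation for packing problems. Our welfare bounds concern worst-case ratios. They do not settle whether TIE transformations can preserve expected welfare under a product prior~\cite{CIL,GLT}. Finally, the exponent $1/4$ comes from the decoding radius in Fact~\ref{fact.gs}. We do not know whether explicit problems can reach the exponent $1/2$ of the next section.

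\section{Tight Bounds for TIE Transformations}
\label{sec.blackbox}

We now turn to the query model. Here $S$ need not be efficiently decodable, so we can choose it at random. This doubles the exponent and removes the complexity assumption.

\subsection{Main theorems}

\begin{thm}
\label{thm.tight}
Let $s$ be an integer with $1\le s\le n$.
\begin{enumerate}
\item[(a)] If $\{0,1\}\subseteq V_i$ for all $i$, then every TIE transformation with at most $(n/s)^s$ queries has loss at least $\frac1{60}\sqrt{n/s}$ on some instance and deterministic algorithm.
\item[(b)] If $|V_i|=2$ for all $i$, then some deterministic truthful transformation with at most $(n+2)(en/s)^s$ queries has loss at most $5\sqrt{n/s}$ on every instance and deterministic algorithm.
\item[(c)] If $V_i=[0,\infty)$ for all $i$, then some deterministic truthful transformation with $O(n\log n)$ queries has loss at most $\sqrt{3n}$ on every instance and deterministic algorithm.
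\end{enumerate}
\end{thm}

Taking $s$ constant shows that the optimal loss on deterministic algorithms with polynomially many queries is $\Theta(\sqrt n)$, both on $\{0,1\}^n$ and on $[0,\infty)^n$. On $\{0,1\}^n$ the bounds also match for larger budgets, because $(n+2)(en/s)^s\le(en/s)^{2s}\le(n/(4s))^{4s}$ whenever $n/s\ge44$.

The hard algorithms in part (a) have polynomially small ratios. At the price of a logarithmic factor we can make them nearly optimal.

\begin{thm}
\label{thm.nearopt}
Let $\eps\in(0,1)$, $n\ge2$ and $Q\ge1$. Suppose that $p=\sqrt{\log_2(nQ)/n}$ is at most $1/12$, and let $V_i=\{p,1\}$. There is a family of pairs $(\Feas,\alg)$, with $|\Feas|=2$, $\alg$ deterministic and $\apx_\Feas(\alg)\ge1-\eps$, with the following property. If a $Q$-query transformation $\calt$ with a feasibility oracle is feasible and TIE on every pair in the family, then $\apx_\Feas(\calt(\alg))\le37p/\eps$ for one of them.
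\end{thm}

In particular, retaining a constant approximation ratio can require $2^{\Omega(n)}$ queries.

\subsection{Lower bounds}

Let $S$ contain each agent independently with probability $p$. We use the following Chernoff bound. If $W$ is a sum of independent $[0,1]$-valued variables and $\lambda>0$, then $\Pr[W\ge\lambda]\le(e\,\E[W]/\lambda)^\lambda$. This is at most $2^{-\lambda}$ when $\lambda\ge6\,\E[W]$.

\begin{lem}
\label{lem.hide}
Suppose $pn\ge8$. Let $O_S$ be an oracle that depends on $S$, and let $O$ be a fixed oracle. Suppose that on each fixed query they disagree with probability at most $\delta$ over $S$. Then for every randomized procedure making at most $Q$ queries there is a set $S$ with $|S|\ge pn/2$ for which the procedure, run with $O_S$, makes a query on which they disagree with probability at most $2Q\delta$.
\end{lem}
\begin{proof}
Fix the coins of the procedure. Its run with $O$ makes a fixed list of queries, and its run with $O_S$ follows that list until the first disagreement. So a disagreement has probability at most $Q\delta$ over $S$ and the coins. By Chebyshev's inequality, $\Pr[|S|<pn/2]\le4/(pn)\le1/2$. Averaging over the sets with $|S|\ge pn/2$ proves the lemma.
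\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.nearopt}]
For each set $S$ of agents let
\[
X_S=\Big(1+\frac\eps2\Big)\one+\frac{\eps}{12p}\one_S,\qquad \Feas_S=\{\one,X_S\}.
\]
Algorithm $\alg_S$ returns $X_S$ if $v(S)>6p\|v\|_1$, and $\one$ otherwise. In the first case it is optimal. In the second, $v\cdot X_S\le(1+\eps)\|v\|_1$. So its ratio is at least $1-\eps$.

Let $O$ answer every query to the algorithm with $\one$, and declare only $\one$ feasible. Every $v\in V$ has $6p\|v\|_1\ge6p^2n$, so the Chernoff bound gives $\Pr[\alg_S(v)\ne\one]\le2^{-6p^2n}=(nQ)^{-6}$. A fixed vector equals $X_S$ for at most one $S$, and so with probability at most $(1-p)^n\le e^{-12p^2n}\le(nQ)^{-6}$.

Run $\calt$ on bids $\one$, and then test its output for feasibility as an extra query. An output of $X_S$ causes a disagreement with $O$. Since $pn\ge12p^2n\ge12$, Lemma~\ref{lem.hide} gives a set $S$ with $|S|\ge pn/2$ such that $X_S$ is returned with probability at most $2(Q+1)(nQ)^{-6}\le p$.

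Let $v$ equal $1$ on $S$ and $p$ elsewhere. By Lemma~\ref{lem.chain} with $\rho=0$, the probability of $X_S$ on bids $v$ is also at most $p$. We have $v\cdot\one\le|S|+pn\le3|S|$ and $\OPT(v)\ge\eps|S|/(12p)$. The ratio at $v$ is therefore at most $p+36p/\eps\le37p/\eps$.
\end{proof}

To remove the logarithm, we let the default answer depend on the query. The resulting variation among default answers is made harmless by giving a very large amount to the agents outside $S$.

\begin{proof}[Proof of Theorem~\ref{thm.tight}(a)]
Let $p=\sqrt{s/n}$, so that the number of queries is $Q\le p^{-2s}$. If $p>1/16$ the claimed loss is less than $1$, and an instance with one feasible allocation suffices. So assume $p\le1/16$. Set
\[
r=\lceil3s\log_2(1/p)\rceil,\qquad H=3n/p,\qquad\beta=6p/H.
\]
Since $\log_2t\le\sqrt t$ for $t\ge16$, we have $r\le4s/\sqrt p\le n$.

Let $R(v)$ be the set of the $r$ highest bidders, with ties broken by index, and let
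\[
P(v)=6p\one+2\cdot\one_{R(v)}.
\]
Call $v$ \emph{revealing} if $v(S)>v\cdot P(v)$ or $|R(v)\cap S|\ge12s$. The feasible allocations are
\[
X_S=\one_S+H(\one-\one_S),\qquad Z_S=\one_S/\beta,\qquad\text{and } P(v)\text{ for each non-revealing } v.
\]
Algorithm $\alg_S$ returns $X_S$ on revealing inputs and $P(v)$ on the others. Its welfare is always at least $v(S)=\beta\,v\cdot Z_S$. It is also at least $6p\|v\|_1=\beta H\|v\|_1$, and every feasible allocation other than $Z_S$ has entries at most $H$. So the ratio of $\alg_S$ is at least $\beta$.

We next bound the probability that a fixed $v$ is revealing. Write $R=R(v)$. The mean of $|R\cap S|$ is $rp\le4s\sqrt p$, so
\[
\Pr[|R\cap S|\ge12s]\le(e\sqrt p/3)^{12s}\le p^{6s}.
\]
If $v(S)>v\cdot P(v)$, then $v(S\setminus R)>6p\|v\|_1+v(R)$. Let $m$ be the smallest bid in $R$. If $m=0$ this event is impossible. Otherwise $v(S\setminus R)/m$ is a sum of independent $[0,1]$-valued variables. The threshold $(6p\|v\|_1+v(R))/m$ is at least six times its mean, and at least $r$. So the event has probability at most $2^{-r}\le p^{3s}$. In total, $v$ is revealing with probability at most $2p^{3s}$.

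Apply Lemma~\ref{lem.hide} with $O(v)=P(v)$, noting that $pn=s/p\ge16$. We obtain a set $S$ with $|S|\ge pn/2$ such that $\calt(\alg_S)$ returns $X_S$ on bids $\one$ with probability at most $4Qp^{3s}\le4p$. By Lemma~\ref{lem.chain} with $b=0$ and $\rho=3$, it returns $X_S$ on bids $\one_S$ with probability at most $5p$.

At the bids $\one_S$, the welfare of $X_S$ is $|S|$. Every feasible $P(v)$ has welfare at most $6p|S|+24s\le54p|S|$, because $s=p^2n\le2p|S|$. The transformation never receives $Z_S$, and so never returns it. Its expected welfare is thus at most $59p|S|$, while the optimum is at least $|S|/\beta$. Its ratio is at most $59p\beta$, and its loss is at least $1/(59p)$.
\end{proof}

\subsection{Matching transformations}

Both transformations make a sequence of queries that does not depend on the bids. They then return the observed allocation of largest reported welfare. Such a rule maximizes welfare over a fixed range, so it is truthful with VCG payments. It remains to choose the queries.

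For the analysis, fix bids $v$ and let $M$ be the welfare obtained. Then $v\cdot x\le M$ for every convex combination $x$ of observed allocations. Let $\beta=\apx_\Feas(\alg)>0$, and let $Z$ be $\beta$ times an optimal allocation for $v$. The guarantee of $\alg$ gives
\begin{equation}
\label{eq.cover}
u\cdot Z\le u\cdot\alg(u)\qquad\text{for all } u\in V.
\end{equation}
We must bound $v\cdot Z$ in terms of $M$. The transformations do not need to know $\beta$.

\begin{proof}[Proof of Theorem~\ref{thm.tight}(b)]
Write $V_i=\{\ell_i,h_i\}$ with $\ell_i<h_i$. Let $v^T$ be the profile whose set of high bidders is $T$, and let $g(T)=v^T\cdot\alg(v^T)$.

The transformation first queries every $v^T$ with $|T|\le s$. There are at most $(en/s)^s$ of these. For each positive number $\mu$ among the resulting values $g(T)$, it sets $\theta=\mu/\sqrt{ns}$ and runs the following process for $t\in[0,1]$:
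\[
x(0)=0,\qquad T(t)=\{i:h_ix_i(t)<\theta\},\qquad \frac{dx}{dt}=\alg\big(v^{T(t)}\big).
\]
Allocations are nonnegative, so $T(t)$ only shrinks. The process therefore has at most $n+1$ linear pieces and uses at most $n+1$ queries. This gives the stated query bound. The endpoint $x(1)$ is a convex combination of observed allocations.

Now let $v=v^B$, and let $\mu=\max\{g(T):T\subseteq B,\ |T|\le s\}$. Since $v^T\le v$ for $T\subseteq B$, we have $\mu\le M$. By~\eqref{eq.cover}, the agents outside $B$ contribute at most $g(\emptyset)\le\mu$ to $v\cdot Z$, and any group of at most $s$ agents of $B$ contributes at most $\mu$. If $\mu=0$ then $v\cdot Z=0$. Otherwise consider the process run for this $\mu$.

Each $i\in B\setminus T(1)$ has $h_ix_i(1)\ge\theta$, so there are at most $M/\theta$ such agents. Splitting them into groups of at most $s$ shows that they contribute at most
\[
\Big(\frac{M}{s\theta}+1\Big)\mu=M\sqrt{n/s}+\mu .
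\]
The agents of $B\cap T(1)$ belong to $T(t)$ for every $t$. By~\eqref{eq.cover}, their contribution is at most $g(T(t))$ for every $t$, and hence at most
\[
\int_0^1g(T(t))\,dt\le\ell\cdot x(1)+\sum_i\int_{\{t:\,i\in T(t)\}}h_i\frac{dx_i}{dt}\,dt\le M+n\theta=M+\mu\sqrt{n/s}.
\]
Adding the three contributions gives $v\cdot Z\le(2\sqrt{n/s}+3)M\le5\sqrt{n/s}\,M$.
\end{proof}

For unrestricted values we look instead for an approximately proportionally fair point, using Frank--Wolfe style updates.

\begin{proof}[Proof of Theorem~\ref{thm.tight}(c)]
Query each $e_i$ and let $a_i=\alg_i(e_i)$. By~\eqref{eq.cover}, $Z_i\le a_i$. Agents with $a_i=0$ contribute nothing to $v\cdot Z$, and we omit them from the sums over agents below.

Start with $x$ equal to the average of the $n$ allocations $\alg(e_j)$, and repeat the following step. Let $u_i=1/x_i$ if $x_i<a_i$, and $u_i=0$ otherwise. Query $u$. If $u\cdot\alg(u)<2n$, stop. Otherwise replace $x$ by
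\[
\frac{x+\alg(u)/(2n)}{1+1/(2n)}.
\]
The vector $x$ is always a convex combination of observed allocations.

The potential $\Phi=\sum_i\ln\min\{x_i/a_i,2\}$ is initially at least $-n\ln n$, and it never exceeds $n\ln2$. In a step that does not stop, the numbers $r_i=u_i\alg_i(u)/(2n)$ sum to at least $1$. Adding $\alg(u)/(2n)$ to $x$ raises $\Phi$ by at least $\sum_i\ln(1+\min\{r_i,1\})\ge\ln2$. Dividing by $1+1/(2n)$ lowers it by at most $1/2$. So the loop stops after $O(n\log n)$ steps.

At the end, \eqref{eq.cover} gives $u\cdot Z<2n$, and each agent with $u_i=0$ has $Z_i\le a_i\le x_i$. Hence $\sum_iZ_i/x_i\le3n$. Also $v_iZ_i\le v_ia_i\le v\cdot\alg(e_i)\le M$. By Cauchy--Schwarz,
\[
(v\cdot Z)^2\le\Big(\sum_i\frac{Z_i}{x_i}\Big)\Big(\sum_i(v_iZ_i)(v_ix_i)\Big)\le3nM\,(v\cdot x)\le3nM^2 .\qedhere
\]
\end{proof}

\section{A Near-Linear Lower Bound for Makespan}
\label{sec.makespan}

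Chawla et al.~\cite{CIL} also showed that BIC transformations can increase expected makespan by a factor $\Omega(n^{1/4})$, and they noted that their construction extends to $\Omega(n^{1/2-\delta})$. We modify it so that every answer of the algorithm has the same shape. A single averaging argument then shows that the transformation fails with constant probability, which gives a nearly linear bound.

\subsection{Problem definition and main theorem}

The agents are machines, $v_i$ is the speed of machine $i$, and $x_i$ is the work assigned to it. The makespan is $\max_ix_i/v_i$. Under a BIC rule, the expected work of a machine is non-decreasing in its speed.

\begin{thm}
\label{thm.makespan}
Let $n\ge1200$, $Q\ge1$, $r=\lceil10\ln(50Q)\rceil$ and $\alpha=n/(10r)$, and suppose $\alpha\ge2$. Let the speeds be uniform on $\{1,\alpha\}^n$. For every $Q$-query BIC transformation $\calt$ there is a deterministic algorithm $\alg$ of expected makespan at most $2$ such that $\calt(\alg)$ has expected makespan at least $\alpha/10=\Omega(n/\log(2Q))$.
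\end{thm}

\paragraph{Problem Instance.}
Let $b=\lceil2n/5\rceil$, so that $r\le b\le n/2$. There are $n-b$ jobs of length $1$ and $r$ jobs of length $\alpha$. The total work is $W=n-b+n/10\le0.7n$. The feasible schedules are those in the range of the algorithm below.

\paragraph{The Algorithm.}
For each speed vector $u$, let $B(u)$ be the set of the $b$ fastest machines, with ties broken by index. Choose a uniformly random $r$-element set $J(u)\subseteq B(u)$, independently for each $u$. These choices define a deterministic algorithm $\alg$. On input $u$ it puts one long job on each machine of $J(u)$, and one unit job on each machine outside $B(u)$.

\subsection{Transformation Analysis}

\begin{lem}
\label{lem.mkalg}
For every choice of the sets $J(u)$, the expected makespan of $\alg$ is at most $2$.
\end{lem}
\begin{proof}
The makespan is at most $1$ if at least $2n/5$ machines are fast, and it is always at most $\alpha\le n$. By Hoeffding's inequality its expectation is at most $1+ne^{-n/50}\le2$.
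\end{proof}

Let $L$ be the set of slow machines in the true input. Call a query $u$ \emph{lucky} if $|L\cap B(u)|>n/20$ and $L\cap J(u)=\emptyset$.

\begin{lem}
\label{lem.lucky}
On every input, $\calt$ makes a lucky query with probability at most $1/50$, over its coins and the choice of $\alg$.
\end{lem}
\begin{proof}
When $u$ is first queried, $J(u)$ is independent of everything seen so far. If $|L\cap B(u)|>n/20$, then $L$ contains more than a tenth of $B(u)$. So $J(u)$ avoids $L$ with probability at most $(9/10)^r\le1/(50Q)$. Sum over the queries.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.makespan}]
Let $x$ be the schedule returned by $\calt(\alg)$ on a random input. Each machine is equally likely to be slow or fast, and by BIC its expected work when slow is at most its expected work when fast. Summing over machines gives $\E[x(L)]\le W/2\le0.35n$. This holds for every $\alg$, and hence for a random one. By Markov's inequality, $x(L)<0.4n$ with probability at least $1/8$.

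Hoeffding's inequality gives $\Pr[|L|<0.45n]\le e^{-n/200}\le1/200$. Together with Lemma~\ref{lem.lucky}, this shows that with probability at least $1/8-1/200-1/50=1/10$ we have $x(L)<0.4n$, $|L|\ge0.45n$, and no lucky query.

Suppose all three hold. We have $x=\alg(u)$ for some query $u$. Every machine of $L\setminus B(u)$ has a unit job, so $|L\cap B(u)|\ge|L|-x(L)>n/20$. Since $u$ is not lucky, some slow machine has a long job, and the makespan is $\alpha$. Thus the expected makespan of $\calt(\alg)$ is at least $\alpha/10$ on average over $\alg$, and therefore for some $\alg$. Lemma~\ref{lem.mkalg} completes the proof.
\end{proof}

The proof also applies when $Q$ bounds only the expected number of queries. In that model, with $Q$ polynomial, the bound is within a logarithmic factor of the best possible for instances with two speeds and fixed total work such as ours. Indeed, the total load $\sum_ix_i/v_i$ lies between the makespan and $n$ times the makespan, and $W$ minus the total load is the welfare for the values $1-1/v_i$. The BIC transformation of~\cite{DHKN} preserves expected welfare up to an arbitrarily small additive error. Up to that error, it increases the expected makespan by a factor of at most $n$.

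\end{document}
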